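\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\We}{W_{\mathrm{ext}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inv}{Inv}

\title[The classical limit of Radon transforms]{The classical limit of Radon transforms\\ on partial flag varieties}
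\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We equip the Radon transforms between twisted D-modules on partial flag varieties with their Hodge filtrations and prove that they are equivalences of filtered derived categories. Their classical limits are derived equivalences of cotangent bundles with Cohen--Macaulay kernels. This extends a theorem of Cautis, Dodd and Kamnitzer from Grassmannians to all partial flag varieties and all rational twists. We compute the limits in terms of tilting bundles, and we prove that the associated graded of any twisted mixed Hodge module has no higher Ext from the corresponding tilting bundle. As the twist varies, the limits give an action of the fundamental group of the complexified K\"ahler moduli space.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the classical limit of the Radon transforms, or intertwining functors, for twisted D-modules on partial flag varieties. Let $P$ and $P'$ be associate parabolic subgroups of a complex semisimple group $G$. Yahiro \cite{Yah}, extending work of Beilinson and Bernstein \cite{BB} and Marastoni \cite{Mar}, proved that the Radon transform from $G/P$ to $G/P'$ is a derived equivalence. The cotangent bundles of $G/P$ and $G/P'$ are symplectic resolutions of the same affine variety, and one would like the Radon transform to degenerate to a derived equivalence between them. This requires a filtration on its kernel. We show that the Hodge filtration works in all cases (Theorem \ref{main1}), and we compute the resulting equivalence (Theorem \ref{main2}). We also find a replacement for the global section functor in the limit. It is a derived equivalence, it commutes with the Radon transforms, and it is exact on Hodge modules (Theorem \ref{main3}).

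We first describe what was known.

The flops between the varieties $T^*(G/P)$ are built from the stratified Mukai flops of types $A$, $D$ and $E_6$ \cite{Nam2}. The obvious correspondence need not give an equivalence \cite{Nam1}. In type $A$, equivalences were constructed from categorical Lie algebra actions by Cautis, Kamnitzer and Licata \cite{CKL,CK}. Cautis, Dodd and Kamnitzer \cite{CDK} then found that for Grassmannians this equivalence is the associated graded of the untwisted Radon transform with its Hodge filtration. They proposed that the same construction should give an equivalence between a cominuscule flag variety and its opposite.

For the full flag variety, Bezrukavnikov and Riche \cite{Ric,BR} constructed an action of the affine braid group on coherent sheaves. Its relation to Hodge modules goes back to Tanisaki \cite{Tan} in K-theory. See Virk \cite{Vir} for derived categories, and Davis and Mason-Brown \cite{DMB} for intertwining functors on twisted Hodge modules. Bezrukavnikov and Mirkovi\'c \cite{BM} constructed a tilting bundle $\cE$ on $T^*(G/B)$ adapted to this action. The algebra $\sA=\End(\cE)$ is the \emph{noncommutative Springer resolution}.

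For general $P$, the existence of tilting bundles and of derived equivalences follows from quantization in characteristic $p$, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} and Kaledin \cite{Kal}. Boger \cite{Bog} used that method to obtain groupoid actions of the kind predicted by Bezrukavnikov and Okounkov (see \cite{ABM}). These existence statements are therefore not new. What is new here is that the equivalences are limits of Radon transforms over $\bC$, with a uniform formula for the kernel, and that the tilting bundles control the Hodge filtration.

We now state the results. For a set $I$ of simple roots put $X_I=G/P_I$ and $Y_I=T^*X_I$. Let $V_I$ be the affine space of real weights $\lambda$ with $\langle\lambda,\check\alpha\rangle=1$ for all $\alpha\in I$. A rational point $\lambda\in V_I$ is called a \emph{twist}. It defines the sheaf $\cD^\lambda_I$ of differential operators on the fractional line bundle $\cO(\lambda-\rho)$ on $X_I$. Let $w$ be an element of the Weyl group such that $J=wI$ consists of simple roots. The two Radon transforms from $\cD_I^\lambda$-modules to $\cD_J^{w\lambda}$-modules have kernels $K^\lambda_{w,+}$ and $K^\lambda_{w,!}$, which are mixed Hodge modules on $X_J\times X_I$. Their associated graded sheaves $S^\lambda_{w,+}$ and $S^\lambda_{w,!}$ are coherent sheaves on $Y_J\times Y_I$.

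\begin{thm}[Theorem \ref{thmequiv}]\label{main1}
The kernels $K^\lambda_{w,+}$ and $K^{w\lambda}_{w^{-1},!}$ define equivalences of filtered derived categories, mutually inverse up to a shift of the filtration. The sheaves $S^\lambda_{w,+}$ and $S^{w\lambda}_{w^{-1},!}$ are Cohen--Macaulay and define mutually inverse equivalences between $D^b\Coh(Y_I)$ and $D^b\Coh(Y_J)$.
\end{thm}

The case of an integral twist and opposite cominuscule parabolics is the equivalence proposed in \cite{CDK}.

We call $\lambda\in V_I$ \emph{generic} if $\langle\lambda,\check\beta\rangle\notin\bZ$ for every root $\beta$ outside the span of $I$. The connected components of the generic locus are the \emph{alcoves} of $V_I$. For generic $\lambda$ the two sheaves $S^\lambda_{w,?}$ agree and depend only on the alcove, and we write $S^\lambda_w$. For any other $\lambda$ they are equal to the sheaves of two nearby alcoves (Corollary \ref{corgen}). In Definition \ref{defE} we attach to each $\lambda\in V_I$ an object $\cE^\lambda_I$ on $Y_I$. Its definition uses no Hodge theory.

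\begin{thm}[Theorems \ref{thmtilt} and \ref{thmident}]\label{main2}
The object $\cE_I^\lambda$ is a tilting bundle, and $\sA_I^\lambda=\End(\cE_I^\lambda)$ is a quotient of $\sA$. If $\lambda$ is a generic twist, then $\sA_I^\lambda$ and $\sA_J^{w\lambda}$ are the same quotient, and
\[
S^\lambda_w(\cE_I^\lambda)\cong\cE_J^{w\lambda},\qquad
S^\lambda_w\cong(\cE_I^\lambda)^\vee\boxtimes^L_{\sA_I^\lambda}\cE_J^{w\lambda}.
\]
\end{thm}

Thus the functors $R\Hom(\cE_I^\lambda,-)$ commute with the limits of Radon transforms. The next theorem is the corresponding exactness statement.

\begin{thm}[Theorem \ref{thmvan}]\label{main3}
For every twist $\lambda\in V_I$ and every mixed Hodge module $M$ over $\cD_I^\lambda$,
\[
H^k\bigl(Y_I,(\cE_I^\lambda)^\vee\otimes\gr M\bigr)=0\qquad(k>0).
\]
\end{thm}

There is no dominance condition on $\lambda$ and no equivariance condition on $M$. We deduce the theorem from the vanishing theorem of Davis and Vilonen \cite{DV}, which has line bundle coefficients, by applying it to all Radon transforms of $M$. For untwisted modules on $G/B$, a statement of this kind was, as far as we know, first suggested by Bezrukavnikov. See Dodd \cite{Dod} for a $p$-adic approach to such questions.

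Finally, let $V_I^\circ$ be the complement, in the complexification of $V_I$, of the complexified walls of the alcoves. Let $\Gamma_I$ be the group generated by the translations by $\operatorname{Pic}(X_I)$ and the elements $n$ of the Weyl group with $nI=I$. We call the orbifold $V_I^\circ/\Gamma_I$ the complexified K\"ahler moduli space.

\begin{thm}[Theorem \ref{thmpi}]\label{main4}
The functors $S^\lambda_w$ and the line bundles define an action of $\pi_1(V_I^\circ/\Gamma_I)$ on $D^b\Coh(Y_I)$.
\end{thm}

Here an action is a homomorphism to the group of isomorphism classes of autoequivalences. We do not treat higher coherence, and we do not compare this action with the monodromy of the quantum connection.

The paper is arranged as follows. Section \ref{sectpre} collects the facts on Hodge modules and on the affine braid group that we use. Section \ref{sectradon} proves Theorem \ref{main1} by comparison with the full flag variety. Section \ref{sectglob} proves Theorems \ref{main2} and \ref{main3}. Its main tool is a resolution of $\cE_I^\lambda$ which comes from a Cousin complex of Hodge modules. Section \ref{sectpi} proves Theorem \ref{main4}.

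\section{Preliminary}\label{sectpre}

\subsection{Notation}

Let $G$ be semisimple and simply connected, with Borel subgroup $B$, weight lattice $\Lambda$, roots $\Delta$, simple roots $\Pi$ and Weyl group $W$. We take the roots of $B$ to be negative, so that $\cO(\chi)$ on $\cB=G/B$ is globally generated exactly when $\chi$ is dominant. For $I\subset\Pi$ let $\Delta_I$ be the set of roots in the span of $I$, let $\Lambda_I=\operatorname{Pic}(X_I)\subset\Lambda$, and let $\pi_I:\cB\to X_I$ be the projection. Then $V_I=\rho+\Lambda_I\otimes\bR$. We write $V=V_\emptyset$ and $Y=T^*\cB$.

Put $\Inv(w)=\{\beta>0\mid w\beta<0\}$. If $wI=J\subset\Pi$, then $wV_I=V_J$ and $\Inv(w)\cap\Delta_I=\emptyset$. For $\beta>0$ and $\lambda\in V$ put
\[
n_\beta(\lambda)=n^+_\beta(\lambda)=\lceil\langle\lambda,\check\beta\rangle\rceil,\qquad
n^!_\beta(\lambda)=\lfloor\langle\lambda,\check\beta\rangle\rfloor+1.
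\]
We write $\mu\preceq\lambda$ if $n_\beta(\mu)\le n_\beta(\lambda)$ for all $\beta>0$. The $n_\beta$ are constant on each alcove of $V_I$, so this notation also applies to alcoves. The letter $\epsilon$ denotes a sufficiently small positive rational number.

A \emph{kernel} from $Y_I$ to $Y_J$ is an object of $D^b\Coh(Y_J\times Y_I)$ whose support is proper over $Y_J$. We use the same symbol for its Fourier--Mukai functor. Convolution is written by juxtaposition, and its unit is $\one$. Tensoring by $\cO(\chi)$ is denoted by $\theta_\chi$.

A \emph{tilting bundle} is a vector bundle $E$ such that $\Ext^{>0}(E,E)=0$ and $R\Hom(E,-)$ kills no nonzero quasi-coherent complex. The functor $R\Hom(E,-)$ is then an equivalence onto the derived category of $\End(E)$, with inverse $-\otimes^L_{\End(E)}E$. In particular, if $\Ext^{>0}(E,N)=0$, then $N$ has no cohomology sheaves in positive degrees. The dual of a tilting bundle is a tilting bundle.

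Put $d=\dim P_I/B$ and consider
\[
Y\xleftarrow{\ i\ }N_I:=\cB\times_{X_I}Y_I\xrightarrow{\ q\ }Y_I .
\]
The map $i$ is a closed embedding of codimension $d$, and $q$ is a bundle with fibre $P_I/B$. We use the functor $F_I=i_*q^*$ and its left adjoint
\[
F_I^\ell=Rq_*(Li^*(-)\otimes\omega_q)[d].
\]
Achar, Cooney and Riche \cite{ACR} used these functors, up to a twist, to transport t-structures from $Y$ to $Y_I$.

\begin{lem}\label{unique}
Let $C$ and $C'$ be kernels from $Y_I$ to $Y_J$, and assume that $C$ is a sheaf. If $F_JC\cong F_JC'$ as kernels, then $C\cong C'$.
\end{lem}

\begin{proof}
Convolution with $F_J$ is $(i\times1)_*(q\times1)^*$. On coherent sheaves this functor is exact and fully faithful. So $C'$ is a sheaf, and it is isomorphic to $C$.
\end{proof}

\subsection{Twisted Hodge modules}

We use mixed Hodge modules with complex coefficients and their twisted version \cite{SV,DV}. A twisted Hodge module is a monodromic Hodge module on the torus bundle defined by the line bundles in the twist. On an open set where these bundles are trivial it is an ordinary Hodge module, and a change of trivialization tensors it with a unitary connection of rank one. Our twists are rational, so these connections have finite monodromy.

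We write $\gr$ and $\Rees$ for the associated graded and the Rees module of the Hodge filtration, and $\hbar$ for the Rees variable. Overall shifts of filtrations are ignored. The following facts are due to Saito \cite{Sai1,Sai2}. They are local, on the target in the case of (H3), so they hold for twisted modules.

\begin{itemize}
\item[(H1)] The functor $\gr$ is exact, and $\gr M$ is a Cohen--Macaulay sheaf on the cotangent bundle.
\item[(H2)] $\Rees$ commutes with external products. If a closed embedding is non-characteristic for $M$, then the restriction of $M$ is a mixed Hodge module, and its Rees module is the derived restriction of $\Rees M$.
\item[(H3)] For a projective morphism $f$, the cohomology modules of the direct image of $\Rees M$ are the modules $\Rees\cH^kf_+M$.
\item[(H4)] Let $j$ be the inclusion of the complement of a smooth divisor $t=0$. Suppose that $?=+$ and $-1\le a<0$, or that $?={!}$ and $-1<a\le0$. Then the lowest piece of the Hodge filtration of $j_?(\cO t^a)$ is $\cO t^a$, and it generates the filtration.
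\end{itemize}

Call a twisted Hodge module \emph{standard} if its underlying D-module is $j_+$ or $j_!$ of a rank one connection, where $j$ is an affine locally closed embedding of a smooth connected variety. By adjunction it is then $j_+$ or $j_!$ of a rank one Hodge module. Hence the Hodge filtration of a standard module is determined, up to shift, by its underlying D-module.

A \emph{Hodge kernel} from $(X_I,\lambda)$ to $(X_J,\mu)$ is a mixed Hodge module $K$ on $X_J\times X_I$ over $\cD_J^\mu\boxtimes(\cD_I^\lambda)^{\mathrm{op}}$. It acts by derived tensor product over $\cD^\lambda_I$ followed by direct image of sheaves. The convolution $K'\circ K$ is defined in the same way.

The same formulas over the Rees algebras define an action of $\Rees K$ on the \emph{filtered derived category}, that is, the derived category of quasi-coherent graded $\Rees\cD_I^\lambda$-modules. Derived reduction modulo $\hbar$ turns these operations into the Fourier--Mukai transform and the convolution of the sheaves $\gr K$. The unit is $\cD_I^\lambda$, a standard module on the diagonal. The next lemma is a twisted form of an argument from \cite{Tan,Vir}.

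\begin{lem}\label{conv}
Let $K$ be a Hodge kernel from $X$ to $X'$, and let $K'$ be a $G$-equivariant Hodge kernel from $X'$ to $X''$, with the same twist on $X'$. The variety $X$ may be a point. Then the modules $H^k=\cH^k(K'\circ K)$ are Hodge kernels, and
\[
\cH^k(\Rees K'\circ\Rees K)\cong\Rees H^k,\qquad
\cH^k\bigl((\gr K')(\gr K)\bigr)\cong\gr H^k.
\]
\end{lem}

\begin{proof}
Let $\delta:X''\times X'\times X\to X''\times X'\times X'\times X$ be the diagonal embedding. On the restriction of $K'\boxtimes K$ along $\delta$, the twists on $X'$ cancel. By the Spencer resolution, $K'\circ K$ is the D-module direct image of this restriction to $X''\times X$. The same holds for Rees modules.

A conormal vector to $\delta$ has the form $(0,\eta,-\eta,0)$. If it is characteristic for $K'\boxtimes K$, then $(0,\eta)$ is conormal to a $G$-orbit. Since $G$ is transitive on $X'$, this forces $\eta=0$. So $\delta$ is non-characteristic, and the first isomorphism follows from (H2) and (H3). The second follows because Rees modules have no $\hbar$-torsion.
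\end{proof}

We also need the vanishing theorem of Davis and Vilonen.

\begin{thm}[\cite{DV}]\label{DV}
Let $\lambda\in V$ be a twist with $\langle\lambda,\check\beta\rangle\ge0$ for all $\beta>0$, and let $M$ be a mixed Hodge module over $\cD_\emptyset^\lambda$. Then each step of the Hodge filtration of $M$ has no higher cohomology on $\cB$. In particular $H^{>0}(Y,\gr M)=0$.
\end{thm}

\subsection{The affine braid group}

Let $\We=\Lambda\rtimes W$ and $\Wa=\bZ\Delta\rtimes W$, and write $t_\chi$ for translations. Let $A_0\subset V$ be the alcove $0<\langle\lambda,\check\beta\rangle<1$ $(\beta>0)$. The length $\ell(y)$ is the number of walls between $A_0$ and $yA_0$.

The extended affine braid group $\bB$ has generators $T_y$ $(y\in\We)$ and relations $T_yT_{y'}=T_{yy'}$ whenever $\ell(yy')=\ell(y)+\ell(y')$. It contains a copy $\{\theta_\chi\}$ of $\Lambda$, with $\theta_\chi=T_{t_\chi}$ for dominant $\chi$. For $s=s_\alpha$ with $\alpha\in\Pi$ we have
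\begin{equation}\label{bern}
T_s\theta_\chi=\theta_\chi T_s\ \text{ if }\langle\chi,\check\alpha\rangle=0,\qquad
T_s\theta_{s\chi}T_s=\theta_\chi\ \text{ if }\langle\chi,\check\alpha\rangle=1.
\end{equation}
The generator of $\bB$ attached to an affine simple reflection is conjugate to such a $T_s$ \cite[\S2.1]{BM}. Let $Z_s\subset Y\times Y$ be the reduced union of the diagonal and $N_{\{\alpha\}}\times_{Y_{\{\alpha\}}}N_{\{\alpha\}}$.

\begin{thm}[\cite{Ric,BR}]\label{BR}
There is a homomorphism from $\bB$ to the group of isomorphism classes of invertible kernels on $Y$ which sends $T_s$ to $\cO_{Z_s}$ and $\theta_\chi$ to tensoring by $\cO(\chi)$. We have $T_u\cO_Y\cong\cO_Y$ for $u\in W$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.5.1]{BM}}]\label{BM}
There is a tilting bundle $\cE$ on $Y$ with the following properties.
\begin{enumerate}
\item $\Ext^{>0}(\cE,T_y\cE)=0$ for all $y\in\Wa$.
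\item Let $N\in D^b\Coh(Y)$. If $H^{>0}(Y,bN)=0$ for every product $b$ of elements $T_y$, then $\Ext^{>0}(\cE,N)=0$.
\end{enumerate}
\end{thm}

For example, $\cE=\cO\oplus\cO(1)$ will do for $SL_2$. For $x=t_\chi u\in\We$ with $u\in W$, put
\[
\Theta_x=\theta_\chi T_{u^{-1}}^{-1}.
\]
For $\lambda\in V$ let $x_\lambda\in\Wa$ be the element with $\lambda-\epsilon\rho\in x_\lambda A_0$. Then $n_\beta(x_\lambda A_0)=n_\beta(\lambda)$ for all $\beta>0$. The next lemma is essentially contained in \cite[\S1.8]{BM}. We prove it in our conventions.

\begin{lem}\label{alcove}
\begin{enumerate}
\item If $x,x'\in\We$ and $xA_0\preceq x'A_0$, then $\Theta_{x'}=\Theta_xT_{x^{-1}x'}$.
\item For $x\in\Wa$ the object $\Theta_x\cE$ is a tilting bundle. If $x,x'\in\Wa$ and $xA_0\preceq x'A_0$, then $\Ext^{>0}(\Theta_x\cE,\Theta_{x'}\cE)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\Theta_{t_\nu x}=\theta_\nu\Theta_x$, we may assume that $x(0)$ and $x'(0)$ are strictly dominant. For $x=t_\chi u$ we then have $\ell(t_\chi)=\ell(x)+\ell(u^{-1})$, so $\Theta_x=T_x$. Likewise $\Theta_{x'}=T_{x'}$. Since $A_0\preceq xA_0\preceq x'A_0$, we have $\ell(x')=\ell(x)+\ell(x^{-1}x')$.

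(2) The vanishing follows from (1) and Theorem \ref{BM} (1). As $\Theta_x$ is an equivalence, it remains to show that $E=\Theta_x\cE$ is a vector bundle. Choose $\nu\in\bZ\Delta$ with $A_0-\nu\preceq xA_0\preceq A_0+\nu$. Then $\Ext^{>0}(\cE(-\nu),E)=0$ and $\Ext^{>0}(\cE(\nu)^\vee,E^\vee)=0$. So both $E$ and its derived dual lie in nonpositive degrees, and $E$ is a vector bundle.
\end{proof}

\section{Filtered Radon transforms}\label{sectradon}

Let $wI=J\subset\Pi$, and let $\lambda\in V_I$ be a twist. Let
\[
j_w:\bO_w=G\cdot(w^{-1}P_J,eP_I)\hookrightarrow X_J\times X_I.
\]
The orbit $\bO_w$ is a bundle of affine spaces of dimension $\ell(w)$ over each factor. So it is simply connected and $j_w$ is affine. For $\chi\in\Lambda_I$, the pullbacks to $\bO_w$ of $\cO(w\chi)$ from $X_J$ and of $\cO(\chi)$ from $X_I$ are equivariantly isomorphic. Hence $\cD_J^{w\lambda}\boxtimes(\cD_I^\lambda)^{\mathrm{op}}$ restricts on $\bO_w$ to the differential operators on the equivariant line bundle $\cO(w\rho-\rho)\boxtimes\omega_{X_I}$. We regard this line bundle as a Hodge module of rank one.

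\begin{defi}
For $?=+,!$ let $K^\lambda_{w,?}$ be the image of this Hodge module under $j_{w?}$, and put $S^\lambda_{w,?}=\gr K^\lambda_{w,?}$. We write $\widetilde K^\lambda_{w,?}$ and $\widetilde S^\lambda_{w,?}$ for the kernels on the full flag variety with the same $w$ and $\lambda$.
\end{defi}

Up to the labelling of $w$ and $\lambda$, these are the kernels of the intertwining functors of \cite{Yah}. The definition gives
\begin{equation}\label{transl}
S^{\lambda+\chi}_{w,?}\cong\theta_{w\chi}\,S^\lambda_{w,?}\,\theta_{-\chi}\qquad(\chi\in\Lambda_I).
\end{equation}

We begin with a simple reflection on the full flag variety.

\begin{lem}\label{rankone}
Let $s=s_\alpha$ with $\alpha\in\Pi$. If $\chi\in\Lambda$ satisfies $\langle\chi,\check\alpha\rangle=n^?_\alpha(\lambda)$, then $\widetilde S^\lambda_{s,?}\cong\theta_{s\chi}T_s\theta_{-\chi}$.
\end{lem}

\begin{proof}
By \eqref{transl} we may assume that $\chi=0$. Then $a=-\langle\lambda,\check\alpha\rangle-1$ lies in the interval required in (H4).

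The kernel is a left module twisted by $\cO(s\lambda-\rho)\boxtimes\cO(-\lambda-\rho)$. It is supported on the smooth variety $\overline\bO_s=\cB\times_{X_{\{\alpha\}}}\cB$, in which $\bO_s$ is the complement of the diagonal divisor $D$. Let $N$ be the subsheaf of the kernel annihilated by the ideal of $\overline\bO_s$. The Hodge filtration of the kernel is generated by that of $N$.

The normal bundle of $\overline\bO_s$ has determinant $\cO\boxtimes\cO(2\rho-\alpha)$. So $N$ is twisted by $\cO(\mu)\boxtimes\cO(-s\mu)$, where $\mu=s\lambda-\rho$. This fractional line bundle is trivial on $\bO_s$ and has degree $a$ on the fibres of $\overline\bO_s\to\cB$. It is therefore $\cO(aD)$, and $N$ is the $?$-extension of $\cO\sigma^a$, where $\sigma$ is the canonical section of $\cO(D)$.

By (H4), the global section $\sigma^a$ generates the Hodge filtration. So $\widetilde S^\lambda_{s,?}$ is the structure sheaf of a subscheme of $Y\times Y$. Its cycle is the characteristic cycle of the kernel, which is the sum of the two components of $Z_s$. By (H1) the subscheme has no embedded points, so it is $Z_s$.
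\end{proof}

\begin{prop}\label{borel}
The kernel $\widetilde S^\lambda_{w,?}$ depends on $\lambda$ and $?$ only through the integers $n^?_\beta(\lambda)$ for $\beta\in\Inv(w)$. If $x\in\We$ satisfies $n_\beta(xA_0)=n^?_\beta(\lambda)$ for all $\beta\in\Inv(w)$, then
\[
\widetilde S^\lambda_{w,?}\cong\Theta_{wx}\Theta_x^{-1}.
\]
\end{prop}

\begin{proof}
Suppose that $\ell(vw)=\ell(v)+\ell(w)$. Then $\bO_v\times_\cB\bO_w\cong\bO_{vw}$. The embedding $\delta$ of Lemma \ref{conv} is non-characteristic, so its two inverse images agree up to shift, and base change applies for both values of $?$. It gives $\widetilde K^{w\lambda}_{v,?}\circ\widetilde K^\lambda_{w,?}\cong\widetilde K^\lambda_{vw,?}$ as D-modules. This module is standard, so Lemma \ref{conv} gives $\widetilde S^{w\lambda}_{v,?}\widetilde S^\lambda_{w,?}\cong\widetilde S^\lambda_{vw,?}$. Since $\Inv(vw)=\Inv(w)\sqcup w^{-1}\Inv(v)$, both assertions reduce to the case $w=s=s_\alpha$. The first one is then Lemma \ref{rankone}.

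Write $x=t_\chi u$. If $su<u$, then $n_\alpha(xA_0)=\langle\chi,\check\alpha\rangle$ and $\Theta_{sx}\Theta_x^{-1}=\theta_{s\chi}T_s\theta_{-\chi}$. If $su>u$, then $n_\alpha(xA_0)=\langle\chi+\varpi,\check\alpha\rangle$, where $\varpi$ is the fundamental weight of $\alpha$. In this case \eqref{bern} gives
\[
\Theta_{sx}\Theta_x^{-1}=\theta_{s\chi}T_s^{-1}\theta_{-\chi}=\theta_{s(\chi+\varpi)}T_s\theta_{-\chi-\varpi}.
\]
In both cases Lemma \ref{rankone} applies.
\end{proof}

We now compare partial and full flag varieties. The inverse image under $\pi_I$ has the Hodge kernel $E_I=\pi_I^*\cD_I^\lambda$. This is a standard module on the graph of $\pi_I$, and $\gr E_I=F_I$.

\begin{prop}\label{compare}
There is an isomorphism of kernels $F_JS^\lambda_{w,?}\cong\widetilde S^\lambda_{w,?}F_I$.
\end{prop}

\begin{proof}
Let $O\subset\cB\times X_I$ be the preimage of $\bO_w$. The kernel $E_J\circ K^\lambda_{w,?}$ is the inverse image of $K^\lambda_{w,?}$ under the smooth map $\pi_J\times1$. So it is the $?$-extension of a rank one connection on $O$.

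The Levi subgroup of $P_I$ fixes the base point of $\bO_w$ and is transitive on $w^{-1}P_J/B$. Hence $O\cong G/(w^{-1}Bw\cap P_I)$. Since $w$ sends the positive roots in $\Delta_I$ to positive roots, $w^{-1}Bw\cap P_I=w^{-1}Bw\cap B$. So the proper map $1\times\pi_I$ sends the orbit attached to $w$ in $\cB\times\cB$ isomorphically onto $O$. The kernel $\widetilde K^\lambda_{w,?}\circ E_I$ is the direct image of $\widetilde K^\lambda_{w,?}$ under this map. It is therefore also the $?$-extension of a rank one connection on $O$.

The two connections are regular and have the same twist, and $O$ is simply connected. So the two convolutions are isomorphic standard modules. Now apply Lemma \ref{conv}.
\end{proof}

\begin{thm}\label{thmequiv}
The sheaves $S^\lambda_{w,+}$ and $S^{w\lambda}_{w^{-1},!}$ are Cohen--Macaulay and are mutually inverse kernels. Up to a shift of the grading, $\Rees K^\lambda_{w,+}$ and $\Rees K^{w\lambda}_{w^{-1},!}$ are mutually inverse kernels.
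\end{thm}

\begin{proof}
The Cohen--Macaulay property is (H1). Put $x=x_\lambda$. Proposition \ref{borel} gives $\widetilde S^\lambda_{w,+}\cong\Theta_{wx}\Theta_x^{-1}$. The alcove $wxA_0$ contains $w\lambda-\epsilon w\rho$, and $\langle w\rho,\check\beta\rangle<0$ for $\beta\in\Inv(w^{-1})$. So $n_\beta(wxA_0)=n^!_\beta(w\lambda)$ for these $\beta$, and $\widetilde S^{w\lambda}_{w^{-1},!}\cong\Theta_x\Theta_{wx}^{-1}$. By Proposition \ref{compare},
\[
F_I\,S^{w\lambda}_{w^{-1},!}\,S^\lambda_{w,+}\cong\widetilde S^{w\lambda}_{w^{-1},!}\,\widetilde S^\lambda_{w,+}\,F_I\cong F_I.
\]
Lemma \ref{unique} now gives $S^{w\lambda}_{w^{-1},!}S^\lambda_{w,+}\cong\one$.

By Lemma \ref{conv}, the convolution of the two Rees modules is then $\Rees N$ for a single Hodge kernel $N$ with $\gr N\cong\one$. The characteristic cycle of $N$ is the conormal bundle of the diagonal, with multiplicity one. So $N$ is the direct image of a rank one connection on the diagonal. Since $X_I$ is simply connected, $N$ is the standard module $\cD_I^\lambda$.

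The same argument applies to the composition in the other order.
\end{proof}

This proves Theorem \ref{main1}. The filtered equivalences preserve bounded coherent complexes, because these are the compact objects. Setting $\hbar=1$ recovers Yahiro's equivalence for rational twists.

\begin{cor}\label{corgen}
\begin{enumerate}
\item The kernel $S^\lambda_{w,?}$ depends on $\lambda$ and $?$ only through the integers $n^?_\beta(\lambda)$ for $\beta\in\Inv(w)$. In particular, for $\lambda$ in an alcove $A$ of $V_I$ we may write it as $S^\lambda_w$ or $S^A_w$.
\item If $\nu\in\Lambda_I$ is ample, then $S^\lambda_{w,+}\cong S_w^{\lambda-\epsilon\nu}$ and $S^\lambda_{w,!}\cong S_w^{\lambda+\epsilon\nu}$.
\item If $\lambda$ is generic, then $x_{w\lambda}=wx_\lambda$, and $S^{w\lambda}_vS^\lambda_w\cong S^\lambda_{vw}$ for every $v$ with $vJ\subset\Pi$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Propositions \ref{borel} and \ref{compare} and Lemma \ref{unique}, and it implies (2).

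For (3), the walls in $V$ through $w\lambda$ belong to roots in $\Delta_J$. On the coroots of $\Delta_J$ the weights $\rho$ and $w\rho$ agree. So $w\lambda-\epsilon\rho$ and $w(\lambda-\epsilon\rho)$ lie in the same alcove, that is, $x_{w\lambda}=wx_\lambda$. Put $x=x_\lambda$. After convolution with $F_{vJ}$, both $S^{w\lambda}_vS^\lambda_w$ and $S^\lambda_{vw}$ become $\Theta_{vwx}\Theta_x^{-1}F_I$. Apply Lemma \ref{unique}.
\end{proof}

\section{Classical limits and global sections}\label{sectglob}

\subsection{Tilting bundles}

\begin{defi}\label{defE}
For $\lambda\in V_I$ put $\cE_I^\lambda=F_I^\ell\,\Theta_{x_\lambda}\cE\in D^b\Coh(Y_I)$.
\end{defi}

This object depends only on the integers $n_\beta(\lambda)$, so we may always assume that $\lambda$ is rational. For $u$ in the parabolic subgroup $W_I$ put $\hat u=t_{\rho-u\rho}u\in\Wa$. This element fixes $V_I$ pointwise.

\begin{prop}\label{cousin}
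Let $x=x_\lambda$. The object $F_I\cE_I^\lambda$ is represented by a complex of vector bundles in degrees $-d,\dots,0$, whose term in degree $-k$ is
\[
\bigoplus_{u\in W_I,\ \ell(u)=k}\Theta_{\hat ux}\cE.
\]
Moreover $xA_0\preceq\hat uxA_0$ for all $u\in W_I$.
\end{prop}

\begin{proof}
The direct image under $\pi_I$ has a standard Hodge kernel $E_I'$ on the graph of $\pi_I$, with $\gr E_I'=F_I^\ell[-d]$. The convolution $L=E_I\circ E_I'$ is the standard module on the smooth closed subvariety $\cB\times_{X_I}\cB$. By Lemma \ref{conv},
\[
F_IF_I^\ell\cong(\gr L)[d].
\]

This subvariety is the union of the orbits $\bO_u\subset\cB\times\cB$ for $u\in W_I$. The orbit $\bO_u$ has codimension $d-\ell(u)$ in it, and its embedding is affine. So the Cousin complex of this stratification is an exact sequence of mixed Hodge modules
\[
0\to L\to C_d\to\dots\to C_0\to0,\qquad
C_k=\bigoplus_{\ell(u)=k}\cO(\rho-u\rho)\otimes\widetilde K^\lambda_{u,+}.
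\]
The line bundle in $C_k$ changes the twist $u\lambda$ back to $\lambda$. By (H1) the sequence remains exact after applying $\gr$. By Proposition \ref{borel}, the summand of $\gr C_k$ indexed by $u$ is
\[
\theta_{\rho-u\rho}\Theta_{ux}\Theta_x^{-1}=\Theta_{\hat ux}\Theta_x^{-1}.
\]
It sends the vector bundle $\Theta_x\cE$ to the vector bundle $\Theta_{\hat ux}\cE$. In particular no higher direct images occur, so $F_IF_I^\ell\Theta_x\cE$ can be computed term by term. This gives the complex.

Both $xA_0$ and $\hat uxA_0$ have $\lambda$ in their closure, so any wall between them passes through $\lambda$. The alcove $xA_0$ contains $\lambda-\epsilon\rho$, so it lies on the negative side of every such wall.
\end{proof}

\begin{thm}\label{thmtilt}
The object $\cE_I^\lambda$ is a tilting bundle on $Y_I$, and the homomorphism $\sA\to\End(\cE_I^\lambda)$ induced by $F_I^\ell\Theta_{x_\lambda}$ is surjective. If $\mu\preceq\lambda$ in $V_I$, then $\Ext^{>0}(\cE_I^\mu,\cE_I^\lambda)=0$.
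\end{thm}

\begin{proof}
The complex of Proposition \ref{cousin} has length $d$ and is exact outside $N_I$, which has codimension $d$. By the acyclicity lemma of Peskine and Szpiro it has cohomology only in degree $0$. So $i_*q^*\cE_I^\lambda$ is a sheaf of projective dimension at most $d$. By the Auslander--Buchsbaum formula, $q^*\cE_I^\lambda$ has maximal depth on the smooth variety $N_I$, so it is locally free. Hence $\cE_I^\lambda$ is locally free.

By adjunction,
\[
R\Hom(\cE_I^\mu,N)\cong R\Hom(\Theta_{x_\mu}\cE,F_IN).
\]
If this vanishes, then $F_IN=0$, so $N=0$. Now take $N=\cE_I^\lambda$ with $\mu\preceq\lambda$, and put $x=x_\lambda$. We have $x_\mu A_0\preceq xA_0\preceq\hat uxA_0$. By Lemma \ref{alcove}, there is no higher Ext from $\Theta_{x_\mu}\cE$ to any term of the complex. The complex lies in nonpositive degrees, so $\Ext^{>0}(\cE_I^\mu,\cE_I^\lambda)=0$. In particular $\cE_I^\lambda$ is a tilting bundle.

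For $\mu=\lambda$ the same vanishing shows that the augmentation $\Theta_x\cE\to F_I\cE_I^\lambda$ induces a surjection
\[
\End(\Theta_x\cE)\to\Hom(\Theta_x\cE,F_I\cE_I^\lambda)=\End(\cE_I^\lambda).
\]
This map is $a\mapsto e\circ F_I^\ell(a)$, where $e\in\End(\cE_I^\lambda)$ is adjoint to the augmentation. So $e$ has a right inverse, and hence is an automorphism of the vector bundle $\cE_I^\lambda$. Therefore $a\mapsto F_I^\ell(a)$ is surjective.
\end{proof}

\begin{thm}\label{thmident}
Let $\lambda\in V_I$ be a generic twist and let $wI=J\subset\Pi$. Then $S^\lambda_w\cE_I^\lambda\cong\cE_J^{w\lambda}$, the quotients $\sA_I^\lambda$ and $\sA_J^{w\lambda}$ of $\sA$ coincide, and
\[
S^\lambda_w\cong(\cE_I^\lambda)^\vee\boxtimes^L_{\sA_I^\lambda}\cE_J^{w\lambda}.
\]
\end{thm}

\begin{proof}
Put $x=x_\lambda$. Propositions \ref{borel} and \ref{compare} give $\Theta_{wx}^{-1}F_JS^\lambda_w\cong\Theta_x^{-1}F_I$. Take left adjoints and use that $S^\lambda_w$ is an equivalence. We get
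\[
S^\lambda_w\,F_I^\ell\,\Theta_x\cong F_J^\ell\,\Theta_{wx}.
\]
By Corollary \ref{corgen}, $wx=x_{w\lambda}$. Evaluating this isomorphism of functors on $\cE$ and on its endomorphisms proves the first two assertions.

The bundle $\cE_J^{w\lambda}\boxtimes(\cE_I^\lambda)^\vee$ is a tilting bundle on $Y_J\times Y_I$. The associated equivalence sends $S^\lambda_w$ to $R\Hom(\cE_J^{w\lambda},S^\lambda_w\cE_I^\lambda)$, which is the diagonal bimodule $\sA_I^\lambda$. Applying the inverse equivalence gives the formula.
\end{proof}

\subsection{Global sections of Hodge modules}

We first sharpen Theorem \ref{BM} (2).

\begin{lem}\label{criterion}
Let $N\in D^b\Coh(Y)$. If $H^{>0}(Y,T_yN)=0$ for all $y\in\We$, then $\Ext^{>0}(\cE,N)=0$.
\end{lem}

\begin{proof}
Let $s=s_\alpha$ with $\alpha\in\Pi$. By Lemma \ref{rankone} and \eqref{bern} we have $\widetilde S^0_{s,+}\cong T_s$ and $\widetilde S^0_{s,!}\cong T_s^{-1}$. Let $L$ be the standard module on $\overline\bO_s$ with the same twist. There are exact sequences of Hodge modules
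\[
0\to L\to\widetilde K^0_{s,+}\to\cD^0_\emptyset\to0,\qquad
0\to\cD^0_\emptyset\to\widetilde K^0_{s,!}\to L\to0.
\]
Apply $\gr$ and convolve with $T_s$. We get distinguished triangles
\[
T_s\gr L\to T_s^2\to T_s,\qquad T_s\to\one\to T_s\gr L.
\]
So $T_s^2$ is an iterated extension of $\one$, $T_s[1]$ and $T_s$. By conjugation in $\bB$, the same holds for the affine simple reflections.

By Theorem \ref{BM} (2), it suffices to show that the hypothesis on $N$ is preserved by each $T_z$. This is clear if $\ell(z)=0$. So let $z=s$ be a simple reflection of $\Wa$. If $ys>y$, then $T_yT_sN=T_{ys}N$. If $ys<y$, then $T_yT_sN=T_{ys}T_s^2N$ is an iterated extension of $T_{ys}N$, $T_yN[1]$ and $T_yN$. In both cases $H^{>0}(Y,T_yT_sN)=0$.
\end{proof}

\begin{thm}\label{thmvan}
Let $\lambda\in V_I$ be a twist, and let $M$ be a mixed Hodge module over $\cD_I^\lambda$. Then $\Ext^{>0}(\cE_I^\lambda,\gr M)=0$.
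\end{thm}

\begin{proof}
We have $F_I\gr M\cong\gr\pi_I^*M$. By adjunction we may therefore assume that $I=\emptyset$. Put $x=x_\lambda$. By Lemma \ref{criterion} it suffices to prove
\begin{equation}\label{goal}
H^{>0}(Y,T_y\Theta_x^{-1}\gr M)=0\qquad(y\in\We).
\end{equation}

Put $z=xy^{-1}$. Choose $p\in xA_0$ close to $\lambda$, and $p'\in zA_0$ close to the vertex $z(0)$. Choose $u\in W$ such that $u(p-p')$ lies in the closed dominant chamber. Then $uzA_0\preceq uxA_0$. Write $uz=t_\chi v$ with $v\in W$. If $p$ and $p'$ were chosen close enough, then
\[
u\lambda-\chi=u(\lambda-z(0))
\]
also lies in the closed dominant chamber.

Lemma \ref{alcove} (1) gives $\Theta_{ux}=\Theta_{uz}T_y$. Hence, by Proposition \ref{borel},
\[
T_y\Theta_x^{-1}=\Theta_{uz}^{-1}\,\Theta_{ux}\Theta_x^{-1}\cong T_{v^{-1}}\,\theta_{-\chi}\,\widetilde S^\lambda_{u,+}.
\]
The equivalence $T_{v^{-1}}$ fixes $\cO_Y$, so it does not change cohomology. Thus \eqref{goal} is a statement about the cohomology of $N=\theta_{-\chi}\widetilde S^\lambda_{u,+}\gr M$.

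By Lemma \ref{conv}, the cohomology sheaves of $N$ are $\gr M_k$, where
\[
M_k=\cO(-\chi)\otimes\cH^k(\widetilde K^\lambda_{u,+}\circ M).
\]
Up to a line bundle, $\widetilde K^\lambda_{u,+}\circ M$ is the pullback of $M$ to $\bO_u$ followed by the direct image under an affine morphism. So $M_k=0$ for $k>0$. Each $M_k$ is a mixed Hodge module with the dominant twist $u\lambda-\chi$. So $H^{>0}(Y,\gr M_k)=0$ by Theorem \ref{DV}. The hypercohomology spectral sequence gives $H^{>0}(Y,N)=0$.
\end{proof}

It follows that $M\mapsto\Hom(\cE_I^\lambda,\gr M)$ is an exact functor from mixed Hodge modules over $\cD_I^\lambda$ to right $\sA_I^\lambda$-modules, and that
\[
\gr M\cong\Hom(\cE_I^\lambda,\gr M)\otimes^L_{\sA_I^\lambda}\cE_I^\lambda.
\]

\section{Variation of the twist}\label{sectpi}

Fix $I$, and choose a base point in each alcove of $V_I$. For alcoves $A$ and $B$ with base points $a$ and $b$, let $\gamma_{B,A}$ be the path
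\[
t\mapsto a+\bigl(t+\sqrt{-1}\,t(1-t)\bigr)(b-a)\qquad(0\le t\le1)
\]
in $V_I^\circ$. We say that $B$ is \emph{between} $A$ and $C$ if no wall separates $B$ from both $A$ and $C$. By Salvetti's theorem \cite{Sal} (see \cite{Par} for locally finite arrangements), the fundamental groupoid of $V_I^\circ$ on these base points has generators $\gamma_{B,A}$ and relations
\begin{equation}\label{salv}
\gamma_{C,B}\gamma_{B,A}=\gamma_{C,A}\qquad\text{for $B$ between $A$ and $C$.}
\end{equation}
The group $\Gamma_I=\{t_\chi n\mid\chi\in\Lambda_I,\ n\in W,\ nI=I\}$ acts on it by $g\gamma_{B,A}=\gamma_{gB,gA}$.

Call $w\in W$ \emph{adapted} to $(A,B)$ if $wI\subset\Pi$ and $wB\preceq wA$. Such an element exists. Indeed, choose $a\in A$ and $b\in B$ such that $a-b$ is orthogonal to no root outside $\Delta_I$, and choose $w$ such that $w(a-b+\epsilon\rho)$ is dominant. Then $w(a-b)$ is dominant, so $w\Delta_I$ is spanned by simple roots. Also $w$ sends $I$ to positive roots, so $wI\subset\Pi$.

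For an adapted $w$, and for $g=t_\chi n\in\Gamma_I$, define autoequivalences of $D^b\Coh(Y_I)$ by
\[
\Psi_{B,A}=(S_w^B)^{-1}S_w^A,\qquad g_A=\theta_\chi S_n^A.
\]

\begin{thm}\label{thmpi}
The kernel $\Psi_{B,A}$ does not depend on $w$. The assignment $\gamma_{B,A}\mapsto\Psi_{B,A}$ extends to a representation $\gamma\mapsto\Psi_\gamma$ of the fundamental groupoid of $V_I^\circ$, and
\[
(gh)_A\cong g_{hA}h_A,\qquad\Psi_{gB,gA}\,g_A\cong g_B\Psi_{B,A}.
\]
Consequently $\pi_1(V_I^\circ/\Gamma_I)$ acts on $D^b\Coh(Y_I)$, the class of a pair $(g,\gamma:A\to gA)$ acting by $g_A^{-1}\Psi_\gamma$.
\end{thm}

\begin{proof}
Let $w$ and $vw$ both be adapted to $(A,B)$, and let $\beta\in\Inv(v)$. Suppose that a wall belonging to $\beta$ separates $wA$ from $wB$. Then $\check\beta$ is smaller on $wB$ than on $wA$. So the positive coroot $-v\check\beta$ is larger on $vwB$ than on $vwA$, and one of its walls separates them. This contradicts $vwB\preceq vwA$. By Corollary \ref{corgen} (1) we conclude that $S_v^{wA}\cong S_v^{wB}$. Corollary \ref{corgen} (3) then gives
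\[
(S_{vw}^B)^{-1}S_{vw}^A\cong(S_w^B)^{-1}(S_v^{wB})^{-1}S_v^{wA}S_w^A\cong(S_w^B)^{-1}S_w^A.
\]

Let $B$ be between $A$ and $C$. An element adapted to $(A,C)$ is adapted to $(A,B)$ and to $(B,C)$. Using it for all three pairs gives $\Psi_{C,B}\Psi_{B,A}\cong\Psi_{C,A}$, which is \eqref{salv}.

Let $g=t_\chi n$ and $wI\subset\Pi$. By \eqref{transl} and Corollary \ref{corgen} (3),
\[
S_w^{gA}g_A\cong\theta_{w\chi}S_w^{nA}S_n^A\cong\theta_{w\chi}S_{wn}^A.
\]
The case $wI=I$ gives the first identity of the theorem. If $w$ is adapted to $(gA,gB)$, then $wn$ is adapted to $(A,B)$, and
\[
g_B^{-1}\Psi_{gB,gA}\,g_A\cong(\theta_{w\chi}S^B_{wn})^{-1}\theta_{w\chi}S^A_{wn}\cong\Psi_{B,A}.\qedhere
\]
\end{proof}

\end{document}
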